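\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\Qp}{\mathbf{Q}_p}
\newcommand{\Zp}{\mathbf{Z}_p}
\newcommand{\Fp}{\mathbf{F}_p}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Cf}{\mathbf{C}_p^\flat}
\newcommand{\Sig}{\mathfrak{S}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\Sy}{\mathrm{S}}
\newcommand{\Et}{\mathrm{Et}}
\newcommand{\ainf}{\mathbf{A}_{\mathrm{inf}}}
\newcommand{\bcris}{\mathbf{B}_{\mathrm{cris}}}
\newcommand{\bst}{\mathbf{B}_{\mathrm{st}}}
\newcommand{\bdR}{\mathbf{B}_{\mathrm{dR}}}
\newcommand{\dcris}{\mathbf{D}_{\mathrm{cris}}}
\newcommand{\dst}{\mathbf{D}_{\mathrm{st}}}
\newcommand{\ddR}{\mathbf{D}_{\mathrm{dR}}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\RHom}{\mathbf{R}\mathrm{Hom}}
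\newcommand{\Tam}{\mathrm{Tam}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\fib}{\mathrm{fib}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Cont}{\mathrm{Cont}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ol}{\overline}

\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{remark}
\newtheorem{rema}[theo]{Remark}

\title{Tamagawa numbers of semistable representations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The conjecture $C_{\mathrm{EP}}(K,V)$ of Fontaine and Perrin-Riou predicts the quotient of two local Tamagawa numbers. We give a formula for each of the two, for every semistable representation $V$ of the Galois group of any finite extension $K$ of $\Qp$, with no condition on the Hodge--Tate weights. We also prove a duality theorem of which the conjecture is a numerical consequence. This refines the theorem of Benois and Berger. As an application, we determine the Tamagawa numbers of any de Rham representation over all finite extensions $L/K$, up to a factor $p^{O([L:K])}$.
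\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section*{Introduction}

Let $p$ be a prime number and $K$ a finite extension of $\Qp$, with ramification index $e$ and discriminant $d_K$. Let $T$ be a stable lattice in a $d$-dimensional de Rham representation $V$ of $G_K$, and put $T'=T^*(1)$, $V'=V^*(1)$. To a basis $\omega$ of $\det_{\Qp}t_V(K)$, where $t_V(K)=\ddR(V)/\Fil^0$, Bloch and Kato attach a Tamagawa number $\Tam^0_{K,\omega}(T)$. In the notation of \cite[\S2.5]{BB}, the conjecture $C_{\mathrm{EP}}(K,V)$ of \cite{FP} is the formula
\begin{equation}\label{cep}
\frac{\Tam^0_{K,\omega_1}(T)}{\Tam^0_{K,\omega_2}(T')}
=|d_K|_p^{d/2}\left|\Gamma^*(V)\frac{\alpha_{V,K}(\omega_2^{-1}\otimes\omega_1,T)}{\varepsilon(K,V)}\right|_p .
\end{equation}
Benois and Berger \cite{BB} proved it for $p$ odd, $K$ unramified and $V$ crystalline, together with its equivariant and Iwasawa-theoretic forms along the cyclotomic tower. Neither \eqref{cep} nor Kato's local $\varepsilon$-conjecture, which contains it, gives the numerator and the denominator separately. The purpose of this article is to compute them.

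We first describe the terms of the formula. Let $h_1,\dots,h_d$ be the Hodge--Tate weights of $V$, the weight of $\Qp(1)$ being $1$, and put
\[
\kappa(V)=\sum_{h_i\geq1}(h_i-1),\qquad
\gamma(V)=|d_K|_p^{\kappa(V)}\prod_{h_i\geq1}|(h_i-1)!|_p^{[K:\Qp]} .
\]
Suppose that $V$ is semistable. Let $\MM$ be the Breuil--Kisin module of $T$ over $\Sig=W[[u]]$, let $E(u)$ be the Eisenstein polynomial, and let $M\subset\MM[1/E]$ be the image of $\varphi^*\MM$. Put
\[
F^i=M\cap E^i\MM,\qquad t_T=M/(F^0+EM).
\]
Then $t_T[1/p]=t_V(K)$, and we let $\omega_T$ be a basis of $\det_{\Zp}t_T$. The reductions $\ol M\supset\ol F{}^0$ modulo $u$ are lattices in $\dst(V)$. We put $\nu(T)=[N\ol M:N\ol F{}^0]$, which is $1$ if $V$ is crystalline.

In chapter \ref{ch2} we build from $\MM$ two complexes of syntomic type, with maps
\[ \Sy_!(T)\to\Sy_*(T)\to\RG(K,T). \]
If $V$ is crystalline, the first is represented by a complex $F^0\to uF^{-1}\oplus M\to uM$. Our main result is the following, where $\vee$ denotes the Pontryagin dual.

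\begin{thmA}
Let $K$ be any finite extension of $\Qp$ and let $V$ be semistable. For $?\in\{!,*\}$, the complex $\Sy_?(T)$ is perfect, $H^1(\Sy_?(T))$ is a subgroup of $H^1_f(K,T)$ with finite quotient $\Phi_?(T)$, and $H^2(\Sy_?(T))$ is finite. Moreover:
\begin{enumerate}
\item with $c(T)=\#\Phi_!(T)\cdot\#H^2(\Sy_!(T))$, we have
\[ \Tam^0_{K,\omega_T}(T)=\gamma(V)\,\nu(T)^{-1}\,c(T); \]
\item local duality induces an exact triangle
\[ \Sy_*(T')\to\RG(K,T')\to\RHom(\Sy_!(T),\Zp)[-2] \]
and an exact sequence of finite groups
\[ 0\to\Phi_*(T')\to H^2(\Sy_!(T))^\vee\to H^2(\Sy_*(T'))\to\Phi_!(T)^\vee\to0 . \]
\end{enumerate}
\end{thmA}

The integer $c(T)$ plays the part of the number of components of a N\'eron model. By (2), it is controlled by the two groups $H^2$, and it cancels in the quotient \eqref{cep}.

\begin{corB}
Let $w=\max_i\max(h_i,1-h_i)$.
\begin{enumerate}
\item If $V$ is crystalline, then $\Tam^0_{K,\omega_T}(T)=\gamma(V)p^a$ with
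\[ 0\leq a\leq dw\,\bigl(7[K:\Qp]+2v_p(d_K)\bigr). \]
\item Suppose in addition that $e(w-1)<p-1$, and that either $e=1$ or all $h_i$ are $\geq0$. Then $\Tam^0_{K,\omega_T}(T)=|d_K|_p^{\kappa(V)}$.
\item Formula \eqref{cep} holds for every semistable $V$.
\end{enumerate}
\end{corB}

For $K$ unramified, (2) says that the Tamagawa number is $1$ whenever the weights lie in $[2-p,p-1]$. This interval cannot be enlarged, since $\Zp(1-p)$ and $\Zp(p)$ have Tamagawa number $p$ over $\Qp$. Part (3) gives back the main theorem of \cite{BB}, through the descent proved there (remark \ref{recover}).

Our second theorem concerns all de Rham representations.

\begin{thmC}
Let $V$ be de Rham. Fix an $\OO_K$-lattice $\mathfrak t$ in $t_V(K)$, and for $L/K$ finite let $\omega_L$ be a basis of $\det_{\Zp}(\OO_L\otimes_{\OO_K}\mathfrak t)$. There is a constant $C$ such that, for every finite extension $L/K$,
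\[ \bigl|\,v_p(\Tam^0_{L,\omega_L}(T))+\kappa(V)\,v_p(d_L)\,\bigr|\leq C\,[L:K]. \]
\end{thmC}

For $K_n=K(\zeta_{p^n})$, the valuation is therefore $-\kappa(V)\,n\,[K_n:\Qp]+O(p^n)$. The error term has the size of the effect of a change of $\mathfrak t$.

The exact formula descends along tame Kummer extensions of degree prime to $p$, which covers all de Rham representations of dimension $<p-1$ (\S\ref{tame}). We have no exact formula over $K$ when wild inertia acts nontrivially on $\mathbf D_{\mathrm{pst}}(V)$.

Here is the plan. Chapter \ref{ch1} contains reminders on Breuil--Kisin modules, and chapter \ref{ch2} defines the complexes. We compute their determinants in chapter \ref{ch3} and prove the duality in chapter \ref{ch4}. The results above are deduced in chapter \ref{ch5}.

We end with the relation to earlier work. The extensions of \cite{BB} in \cite{LVZ,Na,RJ} concern the $\varepsilon$-conjecture, hence only the quotient \eqref{cep}. For $K$ unramified, individual Tamagawa numbers were computed for $\Zp(n)$ in \cite{BK}, and for weights in an interval of length at most $p-1$ containing $0$ and $1$ in \cite{BK,Be}. Estimates along the cyclotomic tower, under further hypotheses, are in \cite{Le,LLZ}.

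The two closest results are the following. Flach, Krause and Morin \cite{FKM} treat $\Zp(n)$ over any $K$. The idea of using a syntomic logarithm together with the filtration of \cite{AKN} is theirs, and \S\ref{log} adapts it to coefficients. For $K=\Qp$, Bhatt and Lurie \cite{Bh} prove a duality for $F$-gauges, which is the model for theorem A(2); see \cite{La} for characteristic $p$. The generators of \S\ref{rings} and the reduction to two-term complexes come from \cite{LW,AKN}. Related complexes computing $H^1_f$ appear in \cite{Ab,Bh,CGM,DZ,Pe}.

\section{Semistable representations}\label{ch1}

This chapter fixes notation and recalls what we need from integral $p$-adic Hodge theory. The residue field $k_K$ has $q=p^f$ elements, $W=W(k_K)$ and $K_0=W[1/p]$. We fix a uniformizer $\pi$, with minimal polynomial $E\in W[u]$, and set $\varphi(u)=u^p$.

\subsection{Tamagawa numbers}

Let $C_f(V)$ be the complex $\dcris(V)\to\dcris(V)\oplus t_V(K)$, $a\mapsto((1-\varphi)a,\,a\bmod\Fil^0)$, in degrees $0$ and $1$. The fundamental exact sequence identifies its cohomology groups with $H^0(K,V)$ and $H^1_f(K,V)$. Its determinant is $\det^{-1}t_V(K)$.

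If $S$ is a perfect complex of $\Zp$-modules and $\det S[1/p]$ is identified with $\det^{-1}t_V(K)$, we define $\vol_\omega(S)\in p^{\ZZ}$ by $\det S=\Zp\vol_\omega(S)\,\omega^{-1}$. A finite group $Y$ placed in degree $i$ contributes $(\#Y)^{(-1)^{i+1}}$. Let $H^1_f(K,T)$ be the inverse image of $H^1_f(K,V)$. By definition,
\[ \Tam^0_{K,\omega}(T)=\vol_\omega\bigl(H^0(K,T)\oplus H^1_f(K,T)[-1]\bigr). \]
For two lattices in the same space, $[\Lambda:\Lambda']\in p^{\ZZ}$ is the generalized index.

\subsection{The rings $P^n$ and $R^n$}\label{rings}

Put $u_0=u$ and $u_i=u(1+x_i)$. We make $\Sig[x_1,\dots,x_n]$ a $\delta$-ring by $\varphi(1+x_i)=(1+x_i)^p$. Let $P^n_0$ be the $\delta$-ring obtained by freely adjoining the $x_i/E$, and let $P^n$ be its $(p,u)$-adic completion. The $u_i/u$ and $E(u_i)/E(u)$ are units in $P^n$. By the universal property, $P^\bullet$ is therefore a cosimplicial $\delta$-ring, with $u_i$ attached to the vertex $i$.

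For $n=1$, put $z=x/E$ and $z_j=\delta^j(z)$. If $k=\sum k_jp^j$ in base $p$, put $z^{[k]}=\prod z_j^{k_j}$. For general $n$ and $k\in\mathbf N^n$, let $z^{[k]}$ be the product of these elements over the $n$ variables. We set $x^{[k]}=E^{|k|}z^{[k]}$.

\begin{lemm}\label{basis}
The $z^{[k]}$ form a basis of $P_0^n$ over $\Sig$. Over the local ring $\Sig_{(E)}$, those with $|k|\leq i$ span the polynomials of degree $\leq i$ in $x_1/E,\dots,x_n/E$.
\end{lemm}

\begin{proof}
We may assume $n=1$. Give $z_j$ the weight $p^j$, so that $\delta$ multiplies weights by at most $p$. We claim that $z_j^p\equiv c_jz_{j+1}$ modulo terms of smaller weight, with $c_j\in\varphi^{j+1}(E)\Sig^\times$.

For $j=0$, apply $\delta$ to $Ez=x$. This gives $\delta(E)z^p+\varphi(E)z_1=\delta(x)$, where $\delta(E)$ is a unit and $\delta(x)$ has degree $p-1$. Applying $\delta$ to the $j$-th congruence gives
\[ \frac{(c_j+p)^p-c_j^p}{p}\,z_{j+1}^p\equiv\varphi(c_j)z_{j+2}+\delta(c_j)z_{j+1}^p . \]
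The coefficient on the left is divisible by $p$, and $\delta(c_j)$ is a unit. This proves the claim.

It follows that the $z^{[k]}$ with $k\leq i$ span the elements of weight $\leq i$. It also follows that the image of $z^{[k]}$ in $K_0[[u]][x]$ has degree exactly $k$, so these elements are independent. The last assertion holds because the $c_j$ are units in $\Sig_{(E)}$.
\end{proof}

Thus $P^n$ consists of the sums $\sum a_kz^{[k]}$ with $a_k\to0$ in $\Sig$. Let $R^n=\prod_k\Sig\,x^{[k]}$, a closed submodule of $P^n$. Let $B^n=K[[u_0-\pi,\dots,u_n-\pi]]$.

\begin{lemm}\label{ringR}
$R^\bullet$ is a cosimplicial subring of $P^\bullet$ and of $B^\bullet$, and $\varphi(P^n)\subset R^n$. In $P^n/E$ we have $z^{[k]}=\epsilon_kz^k/k!$ with $\epsilon_k\in\Zp^\times$.
\end{lemm}

\begin{proof}
By lemma \ref{basis}, the $x^{[k]}$ form a basis of $\Sig_{(E)}[x_1,\dots,x_n]$. The image of $K_0[u_0,\dots,u_n]$ in $(P^n/E^i)[1/p]$ is therefore the $\Sig[1/p]$-span of the $x^{[k]}$, and it is the quotient of $B^n$ by the $i$-th power of its maximal ideal. An element of $P^n$ lies in $R^n$ exactly when it falls in this image for every $i$. This gives the first assertion.

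Next, $\varphi(z_j)$ is a polynomial in $x$ without constant term, whose denominators are products of $p$ and of $\varphi^i(E)$ with $i\geq1$. Hence $\varphi(z_j)\in R^1\cap EP^1$. This shows that $\varphi(P^n)\subset R^n$ and that $pz_{j+1}\equiv-z_j^p\bmod E$.
\end{proof}

\subsection{Breuil--Kisin modules and $p$-adic Hodge theory}\label{bk}

Let $X\subset\Cf$ be the set of compatible systems of $p$-power roots of $\pi$. It is a $\Zp(1)$-torsor on which $G_K$ acts transitively. A point $(\xi_i)\in X^{n+1}$ defines a map $P^n\to\ainf$, $u_i\mapsto[\xi_i]$. We fix $\xi\in X$ and embed $\Sig$ in $\ainf$ by $u\mapsto[\xi]$.

Du and Liu \cite[\S5]{DL} show that lattices in semistable representations are equivalent to logarithmic prismatic $F$-crystals on $\OO_K$; the crystalline case is \cite{BS}. Evaluating the crystal on $P^\bullet$ gives the following statement, in covariant form.

\begin{theo}\label{duliu}
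There is a tensor functor attaching to a semistable lattice $T$ a finite free $\Sig$-module $\MM$, a cartesian cosimplicial $P^\bullet$-module $\MM^\bullet$ with $\MM^n=\MM\otimes_\Sig P^n$, and an isomorphism $\varphi^*\MM^\bullet[1/E]\simeq\MM^\bullet[1/E]$. At each point of $X^{n+1}$ there is an identification $\MM^n\otimes_{P^n}W(\Cf)=T\otimes W(\Cf)$. These identifications are compatible with $\varphi$, with $G_K$ and with the cosimplicial structure.
\end{theo}

Until the end of \S\ref{mainss}, $V$ is semistable. Let $M\subset\MM[1/E]$ be the image of $\varphi^*\MM$. Then $M\otimes R^\bullet=\MM^\bullet\otimes_{P^\bullet,\varphi}R^\bullet$ is a cosimplicial submodule of $\MM^\bullet[1/E]$. We view cosimplicial modules as complexes, with differential $\dd$.

Let $\mu=[\varepsilon]-1$, where $\varepsilon$ generates $\Zp(1)$. By \cite[Lemma 4.26]{BMS},
\begin{equation}\label{mu}
M\otimes\ainf[1/\mu]=T\otimes\ainf[1/\mu].
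\end{equation}
Applying $\varphi^{-1}$, we get $\MM\otimes\bdR^+=V\otimes\bdR^+$. For $T=\Zp(1)$ one has $M\otimes\ainf=\mu^{-1}\ainf(1)$ and $M=E^{-1}\MM$.

Let $\cS$ be obtained by inverting $p$ in the $p$-completed divided power envelope of $\Sig\to\OO_K$. It maps to $K_0$ (by $u\mapsto0$), to $B^0$ and to $\bcris^+$. For $j\geq1$, $\varphi^j(E)/p$ is a unit of the envelope, so $\varphi$ acts on $M\otimes\cS$. The linear term of $z_j$ is $x/\varphi^j(E)$. The derivative at $x=0$ therefore extends by continuity to
\begin{equation}\label{ell}
\ell:\MM^1[1/E]\to\MM\otimes\cS[1/E],\qquad
\sum_k m_kx^{[k]}\mapsto\sum_{j\geq0}\frac{E^{p^j}}{\varphi^j(E)}\,m_{p^j}.
\end{equation}
The map $\cN=\ell\circ\dd$ extends to a derivation of $M\otimes\cS$ over $u\,\dd/\dd u$, with $\cN\varphi=p\varphi\cN$. Let $D=(M/uM)[1/p]$ and let $N$ be the reduction of $\cN$ at $u=0$. Since $\varphi$ is bijective on $D$ and $N\varphi=p\varphi N$, the operator $N$ is nilpotent.

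Call an element $v$ of $M\otimes\cS$ or of $M\otimes\bcris^+$ \emph{small} if $p^{-am}\varphi^m(v)\to0$ as $m\to\infty$, for every $a$. The operator $1-\varphi$ is bijective on small elements. Multiples of $u$ are small, because $u^{p^m}$ tends to $0$ faster than any geometric progression. So are the elements of the kernel of $M\otimes\cS\to D$, which $\varphi$ sends to multiples of $u$.

If $s_0:D\to M\otimes\cS$ is any $K_0$-linear section, then $s=\lim\varphi^ms_0\varphi^{-m}$ is a section commuting with $\varphi$. The map $\rho=\cN s-sN$ has small values and satisfies $\rho=p^m\varphi^m\rho\varphi^{-m}$, so it is zero.

\begin{prop}\label{hodge}
\begin{enumerate}
\item We have $M\otimes B^\bullet=\ddR(V)\otimes_KB^\bullet$, with $\cN=u\,\dd/\dd u$ in degree $0$, and
\[ E^i\MM\otimes B^0=\sum_j\Fil^{i-j}\ddR(V)\otimes E^jB^0. \]
\item We have $(D,\varphi,N)\simeq\dst(V)$, and $s$ identifies $D^{N=0}$ with $\dcris(V)$.
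\end{enumerate}
\end{prop}

\begin{proof}
A stratified module on a formal disc in characteristic $0$ is constant. Hence $M\otimes B^\bullet=D_K\otimes_K B^\bullet$ with $D_K=\ker\cN$. Evaluation at the points $(\xi,g\xi)$ shows that the image of $D_K$ in $M\otimes\bdR^+\subset V\otimes\bdR$ is fixed by $G_K$. By dimensions, $D_K=\ddR(V)$. The formula for $E^i\MM$ can be checked over $\bdR^+$, where both sides are $\Fil^i(V\otimes\bdR)$.

For $m\in D$, the element $\sum_i(-\log(u/\pi))^is(N^im)/i!$ is killed by $\cN$ and lies in $V\otimes\bst$. This defines an injection $D\to\dst(V)$ compatible with $\varphi$ and $N$, hence an isomorphism.
\end{proof}

\subsection{Galois cohomology}

Let $\cC$ be the $p$-adic completion of $\MM^\bullet[1/E]$ and put $\Et(T)=\fib(1-\varphi:\cC\to\cC)$. Thus $\Et^n=\cC^n\oplus\cC^{n-1}$ and $\dd(a,b)=(\dd a,(1-\varphi)a-\dd b)$. The Alexander--Whitney product gives a product
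\begin{equation}\label{cup}
(a',b')\cup(a,b)=\bigl(a'a,\ b'a+(-1)^{\deg a'}\varphi(a')b\bigr).
\end{equation}
Evaluation at the points $(g_0\xi,\dots,g_n\xi)$ maps $\cC$ to the continuous homogeneous cochains of $G_K$ with values in $T\otimes W(\Cf)$. We obtain a morphism $\Et(T)\to\RG(K,T)$ compatible with products. The following is a standard form of the \'etale comparison; we include the argument.

\begin{prop}\label{etale}
The morphism $\Et(T)\to\RG(K,T)$ is a quasi-isomorphism.
\end{prop}

\begin{proof}
We may work modulo $p$. Let $A^n$ be obtained by inverting $u$ in the $u$-adic completion of the perfection of $P^n/p$. Replacing $\cC^n/p$ by $\MM\otimes A^n$ does not change the fibre of $1-\varphi$. Indeed, this is clear for the colimit along $\varphi$. For the completion, note that $1-\varphi$ is bijective on the lattice generated by $u^a\MM$, for $a\gg0$, at each stage of the colimit and after completion.

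Let $H$ be the stabilizer of $\xi$, so that $A^0=(\Cf)^H$. The Banach algebra $A^n\widehat\otimes_{A^0}\Cf$ is perfect, so its norm is the supremum over its points with values in complete algebraically closed extensions $C'$ of $\Cf$. Such a point lifts to a $\delta$-map $P^n\to W(\OO_{C'})$. This map sends $1+x_i$ to a Teichm\"uller element $[y_i]\equiv1\bmod E$, so $y_i\in\Zp(1)$, and it is determined by the $y_i$. Hence $A^n\widehat\otimes\Cf\to\Cont(X^n,\Cf)$ is an isometry. Its image contains the polynomials, which are dense, so it is bijective.

As $A^0$ is perfectoid, Tate's trace argument shows that $\Cont(X^n,T\otimes\Cf)$ has $H$-invariants $\MM\otimes A^n$ and no higher $H$-cohomology. By Shapiro's lemma, $\Cont(X^{\bullet+1},T\otimes\Cf)$ is a $G_K$-acyclic resolution of $T\otimes\Cf$ with invariants $\MM\otimes A^\bullet$. The Artin--Schreier sequence concludes the proof.
\end{proof}

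\section{The syntomic complexes}\label{ch2}

In this chapter we define subcomplexes of $\cC$, show that each reduces to a complex with two terms, and study their filtration by the powers of $u$.

\subsection{Reduction to two terms}

A \emph{family} $\cL=(\cL^i)_{i\in\ZZ}$ will mean one of the following four sequences of submodules of $\MM[1/E]$, denoted by $M$, $\MM$, $F$ and $G$:
\[ M,\qquad E^i\MM,\qquad F^i=M\cap E^i\MM,\qquad G^i=(M+E^i\MM)[1/p]\cap\MM[1/E]. \]
Each $\cL^i$ is free of rank $d$ over $\Sig$, because $E^{-a}\MM/\cL^i$ is finite free over $\Zp$ for $a\gg0$. It is determined by its localization at $(E)$. Put
\[ C^n(\cL)=\Bigl\{\sum_km_kx^{[k]}\in\MM^n[1/E]\ :\ m_k\in\cL^{-|k|}\text{ for all }k\Bigr\}. \]
Then $C(M)=M\otimes R^\bullet$ and $C(\MM)=\MM^\bullet$. The module $C(F)$ is their intersection and $C(G)$ is the $p$-saturation of their sum. All four are thus cosimplicial $R^\bullet$-submodules of $\cC$, with torsion-free quotients. We have $\varphi(C(\MM))\subset C(M)$. The $u^jC(\cL)$, for $j\in\ZZ$, are also cosimplicial.

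For $m\in\MM[1/uE]$, let $\nabla m$ be the coefficient of $x^{[1]}$ in $\dd m$. Let
\[ \pr:u^jC(\cL)\to[\,u^j\cL^0\overset{\nabla}{\longrightarrow}u^j\cL^{-1}\,] \]
be the identity in degree $0$ and the coefficient of $x^{[1]}$ in degree $1$.

\begin{prop}\label{twoterm}
The map $\pr$ is a quasi-isomorphism. In particular it identifies the module of $1$-cocycles $Z^1(u^jC(\cL))$ with $u^j\cL^{-1}$.
\end{prop}

\begin{proof}
The factor $u^j$ plays no role, and we omit it. Let $C_i$ be defined like $C(\cL)$, with the condition $m_k\in\cL^{i-|k|}$. The descriptions above show that $C_i$ is cosimplicial and that $(R^n\cap E^aP^n)\,C_i^n\subset C^n_{i+a}$.

By lemma \ref{ringR}, the graded ring of $R^n$ contains the divided power algebra $\Zp\langle x_1,\dots,x_n\rangle$, with the cosimplicial structure of the additive group. Moreover
\[ \bigoplus_i(C_i^n/C^n_{i+1})/p=Y\otimes\Fp\langle x_1,\dots,x_n\rangle,\qquad Y=\bigoplus_i(\cL^i/\cL^{i+1})/p. \]
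This is therefore the cobar complex of a comodule $Y$ over $\Fp\langle x\rangle$. Such a comodule is a vector space with a locally nilpotent operator $\Theta$, the coaction being $\sum\Theta^kx^k/k!$. The projection of its cobar complex onto $[Y\overset{\Theta}{\to}Y]$ is a quasi-isomorphism: this is clear if $Y$ is cofree, and every $Y$ has a resolution by two cofree comodules.

So $\pr$ is a quasi-isomorphism on $C_i/C_{i+1}$ modulo $p$. It is one integrally, since all terms are $p$-complete and torsion-free. For $\cL=F$ or $\MM$ we have $C_a=\varprojlim C_a/C_i$, which settles these two families. It also settles $M$, because $C(M)=C_a$ for $\cL=F$ and $a\ll0$. For $\cL=G$ we use $C(G)/C(M)=\varprojlim C_0/C_i$.
\end{proof}

\subsection{Residues}

Put $\gr^jC(\cL)=u^jC(\cL)/u^{j+1}C(\cL)$ and $\ol\cL{}^i=\cL^i/u\cL^i$. The $\ol\cL{}^i$ are $W$-lattices in $D$, and $\varphi(\ol\MM)=\ol M$.

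\begin{lemm}\label{residue}
\begin{enumerate}
\item The value of $\ell$ at $u=0$ gives quasi-isomorphisms
\[ \gr^jC(M)\to[\,\ol M\xrightarrow{j+N}\ol M\,],\qquad
\gr^jC(\MM)\to[\,\ol\MM\xrightarrow{j+N}p^{-1}\ol\MM\,]. \]
\item The complex $\gr^jC(M)$ is acyclic if $p\nmid j$. For every $j$, the map $\varphi:\gr^jC(\MM)\to u^{pj}C(M)/u^{pj+p}C(M)$ is a quasi-isomorphism.
\item For every family, $H^0(\gr^0C(\cL))=\ol\cL{}^0\cap D^{N=0}$.
\end{enumerate}
\end{lemm}

\begin{proof}
(1) These are maps of complexes by the Leibniz rule. By proposition \ref{twoterm}, it suffices to show that $\ell$ is bijective on $1$-cocycles, and we may do so modulo $p$. For $M$, formula \eqref{ell} gives $\ell\equiv\pr$ modulo $(p,u)$.

For $\MM$, note that $P^n/(p,u)$ is the divided power algebra over $k_K$ on the $x_i/E$, again with its additive cosimplicial structure. So $\gr^jC(\MM)/p$ is the cobar complex of a nilpotent operator $\Theta$, and its $1$-cocycles are the sums $\sum_{k\geq1}\Theta^{k-1}(a)z^k/k!$. The map $E(0)\ell$ sends such a sum to $a$ plus a fixed linear combination of the $\Theta^{p^i-1}(a)$, $i\geq1$. This is bijective in $a$.

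(2) The first assertion holds because $N$ is nilpotent. We may then replace the target of $\varphi$ by $\gr^{pj}C(M)$. In the models of (1), the map becomes the pair $(\varphi,p\varphi)$, which is an isomorphism.

(3) The kernel of $\nabla$ on $D$ does not depend on the family, and it is $D^{N=0}$ by (1).
\end{proof}

\subsection{The complexes $\Sy_!(T)$ and $\Sy_*(T)$}\label{defS}

Let $C_!(\cL)$ be the inverse image in $C(\cL)$ of the subcomplex $H^0(\gr^0C(\cL))$ of $\gr^0C(\cL)$. Let $C_*(\cL)$ be the inverse image of the subcomplex formed by all $0$-cochains and by the $1$-cocycles whose class is torsion. Then
\[ uC(\cL)\subset C_!(\cL)\subset C_*(\cL)\subset C(\cL). \]
Both complexes $C_?(\cL)/uC(\cL)$ become quasi-isomorphic to $D^{N=0}$ after inverting $p$. The complex $C(\cL)/C_*(\cL)$ has torsion-free terms, and its only cohomology group is the torsion-free quotient of $H^1(\gr^0C(\cL))$.

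To treat the two cases together, put $(\cA,\cB)=(F,M)$ if $?=\;!$, and $(\cA,\cB)=(\MM,G)$ if $?=*$. We define subcomplexes of $\Et(T)$ by
\[ \Sy_?(T)=\fib\bigl(C_?(\cA)\xrightarrow{1-\varphi}C_?(\cB)\bigr),\qquad
\Sy_?^{(j)}=\fib\bigl(u^jC(\cA)\xrightarrow{1-\varphi}u^jC(\cB)\bigr)\quad(j\geq1). \]
We also put
\[ Q=C(\cB)/C(\cA),\qquad t_?(T)=\cB^0/(\cA^0+E\cB^{-1}). \]
Thus $t_!(T)=t_T$. The terms of $Q$ are finite free over $\Zp$, and $u$ is injective on them. The complex $Q[1/p]$ is the same in the two cases, and $\Sy_!(T)\subset\Sy_*(T)$ is a quasi-isomorphism after inverting $p$.

By proposition \ref{hodge}, the $E$-adic filtration of $(\cB^i/\cA^i)[1/p]=(M/F^i)[1/p]$ has graded pieces $\ddR(V)/\Fil^{i-j}$, $j\geq0$. Hence $t_?(T)[1/p]=t_V(K)$. Put $r=\dim_Kt_V(K)$. Computing the determinant of $u$ on $\cB^i/\cA^i$ gives
\begin{equation}\label{index}
[\ol\cB{}^0:\ol\cA{}^0]=q^{\kappa(V)+r},\qquad[\ol\cB{}^{-1}:\ol\cA{}^{-1}]=q^{\kappa(V)}.
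\end{equation}

\section{Determinants of the syntomic complexes}\label{ch3}

We compare $\Sy_?(T)$ with $Q$, in which the Frobenius no longer appears, and then compute the determinant of $Q$. Put $h=\max(1,h_1,\dots,h_d)$, so that $E^h$ kills $Q$. Put $j_0=\lceil2eh/(p-1)\rceil$.

\subsection{The logarithm}\label{log}

Since $\varphi(E^hC(\cB))\subset C(\cB)$, we have
\[ \varphi^m(u^jC(\cB))\subset\lambda_{j,m}\,u^jC(\cB),\qquad
\lambda_{j,m}=\frac{u^{j(p^m-1)}}{(\varphi(E)\cdots\varphi^m(E))^h}. \]
Consider the subring $\Sig'$ of $(\Sig/E^h)[1/p]$ generated over $\Sig$ by $E/p$. We have $u^e\in p\Sig'$ and $p^{h-1}\Sig'\subset\Sig/E^h$. For $i\geq1$ we have $\varphi^i(E)\in p\Sig'^\times$, as one checks modulo nilpotents. Therefore
\begin{equation}\label{estimate}
\lambda_{j,m}\in p^{\lfloor j(p^m-1)/e\rfloor-(m+1)h+1}\,\Sig/E^h .
\end{equation}
For $b\in uC(\cB)$, the series $\Sigma(b)=\sum_{m\geq0}\varphi^m(b)$ thus converges in $Q[1/p]$. The map $\Sigma$ commutes with $\dd$ and kills $(1-\varphi)uC(\cA)$. It defines a map of complexes $\Sigma:\Sy_?^{(1)}\to Q[1/p][-1]$.

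\begin{prop}\label{logiso}
The map $\Sigma$ induces a quasi-isomorphism $\Sy_?^{(j_0)}\to u^{j_0}Q[-1]$. The complex $\Sy_?^{(1)}$ is perfect, $\Sigma$ is a quasi-isomorphism on $\Sy_?^{(1)}[1/p]$, and it sends $\det\Sy_?^{(1)}$ onto $\det(uQ[-1])$.
\end{prop}

\begin{proof}
Let $j=j_0$. For $m\geq1$ we have $j(p^m-1)/e\geq2mh$, so the exponent in \eqref{estimate} is at least $1$. Hence $\Sigma$ maps $u^jC(\cB)$ to $u^jQ$, and agrees modulo $p$ with the projection. Modulo $p$ we also have
\[ \varphi(u^iC(\cA))\subset u^{pi-eh}C(\cA)\subset u^{i+1}C(\cA)\qquad(i\geq j), \]
so $1-\varphi$ is an automorphism of $u^jC(\cA)/p$. The sequence
\[ 0\to u^jC(\cA)\xrightarrow{1-\varphi}u^jC(\cB)\xrightarrow{\ \Sigma\ }u^jQ\to0 \]
is therefore exact modulo $p$. It is exact because its terms are $p$-complete and torsion-free.

For $i\geq1$, the Frobenius induces zero on $\gr^i$, so that
\begin{equation}\label{graded}
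\Sy_?^{(i)}/\Sy_?^{(i+1)}\simeq(u^iQ/u^{i+1}Q)[-1].
\end{equation}
These complexes have finite total cohomology by proposition \ref{twoterm}. Passing from the index $j$ to the index $1$ thus changes the two determinants by the same factor.
\end{proof}

\begin{prop}\label{tangent}
The constants $\ddR(V)\subset M\otimes B^0$ give a quasi-isomorphism $t_V(K)\to Q[1/p]$. If $\omega$ is a basis of $\det t_?(T)$, then
\[ \vol_\omega(uQ[-1])=\gamma(V)\,q^{-\kappa(V)-r}. \]
For every $j$, we have $\#H^1(u^jQ)\leq\gamma(V)^{-1}q^{\kappa(V)}$.
\end{prop}

\begin{proof}
Let $m\in M$ and $i\geq1$. Modulo $M\otimes(R^1\cap E^{i+1}P^1)$, the element $\dd(E^im)$ is equal to $((E+uE'(u)x)^i-E^i)m$. By lemma \ref{ringR}, it follows that
\[ \nabla(E^im)\equiv i\pi E'(\pi)\,E^{i-1}m\pmod{E^iM}. \]
The endomorphism $\nabla\circ E$ of $(M/F^{-1})[1/p]$ therefore preserves the $E$-adic filtration, and acts on the graded piece $\ddR(V)/\Fil^{-i}$ by $i\pi E'(\pi)$. The dimension of this piece is the number of weights $>i$, and $E'(\pi)$ generates the different. Hence
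\begin{equation}\label{detE}
|\det\nolimits_{\Qp}(\nabla\circ E)|_p=\gamma(V)\,q^{-\kappa(V)}.
\end{equation}

By proposition \ref{twoterm}, $u^jQ$ is quasi-isomorphic to $[u^j\cB^0/u^j\cA^0\to u^j\cB^{-1}/u^j\cA^{-1}]$. Multiplication by $E$ in degree $0$ embeds in it the two-term complex given by $\nabla\circ E$ on $u^j\cB^{-1}/u^j\cA^{-1}$. The quotient is $\pi^j\OO_K\otimes t_?(T)$, placed in degree $0$. All three assertions follow.
\end{proof}

\subsection{The Bloch--Kato exponential}

\begin{prop}\label{compare}
There is a quasi-isomorphism $\Sy_?(T)[1/p]\simeq C_f(V)$ with the following properties.
\begin{enumerate}
\item It restricts to $-\Sigma:\Sy_?^{(1)}[1/p]\to t_V(K)[-1]$, and on the quotients it is induced by $s:D^{N=0}\simeq\dcris(V)$.
\item On cohomology it agrees, up to sign, with the map $\Sy_?(T)[1/p]\to\RG(K,V)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may take $?=\;!$. By \S\ref{log}, $\Sy_!(T)[1/p]$ and $\Sy_!^{(1)}[1/p]$ have no cohomology in degrees $\geq2$. It is thus enough to define the map on $0$-cochains and on $1$-cocycles. A $0$-cochain $a$ is sent to $s(\ol a)$.

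A $1$-cocycle is a pair $(c,y)$ with $c\in Z^1(uC(F))$, $y\in M$, $N\ol y=0$ and $\dd y=(1-\varphi)c$. Let $c(g)$ be the value of $c$ at $(\xi,g\xi)$. It is small, and it lies in $V\otimes\bdR^+$. Let $v\in M\otimes\bcris^+$ be the small solution of $(1-\varphi)v=y-s(\ol y)$. The element $(g-1)v-c(g)$ is small and fixed by $\varphi$, hence zero. The class $b$ of $-v$ in $V\otimes\bdR/\bdR^+$ is therefore $G_K$-invariant, that is, $b\in t_V(K)$. We send $(c,y)$ to $(s(\ol y),b)$.

If $(c,y)$ is the coboundary of $a$, then $v=a-s(\ol a)$ and $b=s(\ol a)\bmod\Fil^0$. So we have defined a map of complexes. If $\ol y=0$, then $b=-\Sigma(y)$. This proves (1), and the five lemma shows that the map is a quasi-isomorphism.

In degree $0$, (2) is clear, since $a=s(\ol a)$ if $\varphi(a)=a$. In degree $1$, \eqref{mu} gives $y\in\mu^{-n}T\otimes\ainf$ for some $n$. The operator $(\mu/\varphi^{-1}(\mu))^n-\varphi$ is surjective on $\ainf$, as one sees modulo $p$. Hence $y=(1-\varphi)v_1$ with $v_1\in\varphi^{-1}(\mu)^{-n}T\otimes\ainf$. This element lies in $T\otimes W(\Cf)$ and in $V\otimes(\bcris\cap\bdR^+)$. The Galois class of $(c,y)$ is that of
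\[ g\mapsto c(g)-(g-1)v_1=-(g-1)(v_1-v). \]
Now $(1-\varphi)(v_1-v)=s(\ol y)$, and $v_1-v\equiv b$ modulo $V\otimes\bdR^+$. Up to sign, this class is therefore the image of $(s(\ol y),b)$ under the connecting map of the fundamental exact sequence.
\end{proof}

Put $\nu_!(T)=\nu(T)$ and $\nu_*(T)=[\,\ol G{}^{-1}\cap\nabla D:p^{-1}\ol\MM\cap\nabla D\,]$.

\begin{theo}\label{formula}
The complex $\Sy_?(T)$ is perfect, with cohomology in degrees $0,1,2$. Its $H^0$ is $H^0(K,T)$, its $H^1$ is a subgroup of finite index of $H^1_f(K,T)$, and its $H^2$ is finite. If $\omega$ is a basis of $\det t_?(T)$, then
\[ \Tam^0_{K,\omega}(T)=\gamma(V)\,\nu_?(T)^{-1}\cdot\#\Phi_?(T)\cdot\#H^2(\Sy_?(T)). \]
\end{theo}

\begin{proof}
The first assertion follows from propositions \ref{twoterm} and \ref{logiso}. The group $H^0(\Et(T)/\Sy_?(T))$ is contained in the torsion-free module $\cC^0/C^0_?(\cA)$. It is torsion by propositions \ref{etale} and \ref{compare}, so it vanishes. With proposition \ref{compare}, this gives the assertions on cohomology.

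It remains to show that $\vol_\omega(\Sy_?(T))=\gamma(V)\nu_?(T)^{-1}$. By propositions \ref{logiso} and \ref{tangent} and by \eqref{index}, the subcomplex $\Sy^{(1)}_?$ contributes $\gamma(V)[\ol\cB{}^0:\ol\cA{}^0]^{-1}$. The determinant of $\Sy_?/\Sy_?^{(1)}$ is trivialized by the identity of $\dcris(V)$. Its contribution is thus that of the fibre of the inclusion $C_?(\cA)/uC(\cA)\to C_?(\cB)/uC(\cB)$. For $?=\;!$ this is
\[ [\ol M\cap D^{N=0}:\ol F{}^0\cap D^{N=0}]=[\ol M:\ol F{}^0]/\nu(T). \]
For $?=*$, the map $\pr$ identifies $C_*(\cL)/uC(\cL)$ with $[\ol\cL{}^0\to\ol\cL{}^{-1}\cap\nabla D]$, and we get $[\ol G{}^0:\ol\MM]/\nu_*(T)$.
\end{proof}

\subsection{The groups $H^2$}

\begin{prop}\label{h2}
\begin{enumerate}
\item $\#H^2(\Sy_?(T))\leq q^{j_0\kappa(V)}\cdot\#H^1(u^{j_0}Q)\cdot\#H^1(\gr^0C(\cB))_{\mathrm{tors}}$.
\item $\#H^2(\Sy_!(T))\leq|(j_0-1)!|_p^{-fd}\,q^{\kappa(V)}\,\gamma(V)^{-1}$.
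\item If $e(h-1)<p-1$, then $H^2(\Sy_!(T))=0$.
\item If $V$ is crystalline, then $\#H^2(\Sy_*(T))\leq\gamma(V)^{-1}\,\#H^2(\Sy_!(T))$.
\end{enumerate}
\end{prop}

\begin{proof}
Filter $\Sy_?(T)$ by the $\Sy_?^{(i)}$ with $1\leq i\leq j_0$. We have $H^2(\Sy_?^{(j_0)})=H^1(u^{j_0}Q)$. The group $H^2(\Sy_?/\Sy_?^{(1)})$ is a quotient of $H^1(\gr^0C(\cB))_{\mathrm{tors}}$, and is zero if $?=\;!$. The $H^2$ of \eqref{graded} is a quotient of $\ol\cB{}^{-1}/\ol\cA{}^{-1}$, and if $?=\;!$ it is also a quotient of $\ol M/(i+N)\ol M$. With \eqref{index} and proposition \ref{tangent}, this proves (1) and (2).

(3) The group $H^2(\Sy_!(T))$ is generated by $Z^1(uC(M))$, and even by $Z^1(u^pC(M))$ in view of lemma \ref{residue}(2). Let $j\geq p$ and $j'=j-e(h-1)$, so that $pj'>j$. Since $E^{h-1}M\subset F^{-1}$, proposition \ref{twoterm} shows that $Z^1(u^jC(M))\subset Z^1(u^{j'}C(F))$ modulo $p$. The Frobenius maps the latter into $Z^1(u^{j+1}C(M))$. Hence $Z^1(u^pC(M))/p$ lies in $Z^1(uC(F))/p$, and $1-\varphi$ is bijective on it. Thus $H^2(\Sy_!(T))/p=0$.

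(4) Here $N=0$, so $C_*(\cL)=C_!(\cL)\simeq[\cL^0\to u\cL^{-1}]$. The Frobenius induces zero on $\Sy_*/\Sy_!$. Therefore $H^2(\Sy_*/\Sy_!)$ is the quotient of $uG^{-1}$ by $uM+uE^{-1}\MM+\nabla G^0$. This is a quotient of the cokernel of $u^{-1}\nabla\circ E$ on $G^{-1}/E^{-1}\MM$, which has order $\gamma(V)^{-1}$ by \eqref{detE}.
\end{proof}

\section{Duality}\label{ch4}

The aim of this chapter is to show that $\Sy_!(T)$ and $\Sy_*(T')$ are exact annihilators of one another. Objects attached to $T'$ carry a prime, and those attached to $\Zp(1)$ carry the index $1$.

\subsection{The pairing and the trace}

The pairing $T'\times T\to\Zp(1)$ gives perfect pairings with values in $M_1=E^{-1}\MM_1$, between $M'$ and $M$ and between $E^{-1-i}\MM'$ and $E^i\MM$. Hence $G'^{\,-1-i}$ is the dual of $F^i$. In this chapter, $(\cL',\cL)$ is either $(M',M)$ or $(G',F)$. In both cases $\cL'^{\,-1-i}$ is dual to $\cL^i$.

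The descriptions of $C(F)$ and $C(G')$ as an intersection and a saturated sum give $C(\cL')\cdot C(\cL)\subset C(G_1)$. Modulo $u$, an element of $C_!(\cL)$ is a $0$-cocycle or zero. Hence
\begin{equation}\label{orth}
C_*(\cL')\cdot C_!(\cL)\subset C_*(G_1).
\end{equation}
We have $G_1^0=G_1^{-1}=M_1$. So each $u^jC(M_1)\to u^jC(G_1)$ is a quasi-isomorphism, and $\pr$ gives maps
\[ \gr^0C(G_1)\to C(G_1)/C_*(G_1)\xrightarrow{\ \sim\ }\ol M_1[-1]. \]

\begin{lemm}\label{grdual}
For all $j$, the pairing $\gr^{-j}C(\cL')\otimes_W\gr^jC(\cL)\to\ol M_1[-1]$ is a perfect pairing of perfect complexes of $W$-modules.
\end{lemm}

\begin{proof}
Let $Y'$ and $Y$ be the two complexes modulo $p$; it suffices to treat these. If $m'\in H^0(Y')$ and $c\in Z^1(Y)$, then $\pr(m'c)=\langle m',\pr(c)\rangle$. By proposition \ref{twoterm}, $\pr(c)$ runs through the whole of $\ol\cL{}^{-1}/p$, which is dual to $\ol\cL{}'^{\,0}/p$. So $H^0(Y')$ injects into the dual of $H^1(Y)$. In the same way, $H^0(Y)$ injects into the dual of $H^1(Y')$. Each of $Y$ and $Y'$ is quasi-isomorphic to a complex with two terms of the same dimension. Thus
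\[ \dim H^0(Y')\leq\dim H^1(Y)=\dim H^0(Y)\leq\dim H^1(Y')=\dim H^0(Y'), \]
and both injections are bijective.
\end{proof}

By proposition \ref{h2}(3) and (4), $H^2(\Sy_*(\Zp(1)))=0$. The complex $\Omega=\Et(\Zp(1))/\Sy_*(\Zp(1))$ therefore has top cohomology $H^2(K,\Zp(1))=\Zp$. This gives a morphism $\mathrm{tr}:\Omega\to\Zp[-2]$. Its restriction to $(C(G_1)/C_*(G_1))[-1]$ is a linear form $\tau:\ol M_1\to\Zp$.

\begin{lemm}\label{trace}
The form $\tau$ is nonzero modulo $p$.
\end{lemm}

\begin{proof}
We work modulo $p$. Let $\Omega'$ be the fibre of $1-\varphi:\cC_1/C(\MM_1)\to\cC_1/C(G_1)$. It is a quotient of $\Omega$, and the $H^2$ of the kernel is a quotient of $\ol M_1/p$. So it suffices to prove that $H^2(\Omega')=0$.

This group is the union of the images $U_j$ of the groups $H^1(u^{-j}C(M_1)/C(M_1))$, $j\geq0$. We use lemma \ref{residue}(2). If $p\nmid j$, then $U_j=U_{j-1}$. An element of $U_{pj}$ is the image of $\varphi(a)$ for some $a\in H^1(u^{-j}C(\MM_1)/C(\MM_1))$. It is then also the image of $a$, which lies in $U_j$. By induction, $U_j=U_0=0$ for all $j$.
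\end{proof}

\subsection{The duality theorem}

By \eqref{cup} and \eqref{orth}, the product sends $\Sy_*(T')\otimes\Sy_!(T)$ into $\Sy_*(\Zp(1))$.

\begin{theo}\label{duality}
The product and the trace induce a quasi-isomorphism
\[ \Sy_!(T)\to\RHom\bigl(\Et(T')/\Sy_*(T'),\Zp\bigr)[-2]. \]
\end{theo}

\begin{proof}
Both sides are perfect and all terms are torsion-free, so we may reduce modulo $p$. The trace is then represented by a map of complexes. We say that a pairing is perfect if it identifies the second complex, up to quasi-isomorphism, with the shifted $\Fp$-linear dual of the first.

We first show that the pairing
\begin{equation}\label{half}
\cC'/C_*(\cL')\otimes C_!(\cL)\to\cC_1/C_*(G_1)\to\Fp[-1]
\end{equation}
is perfect. By proposition \ref{twoterm}, the inclusion $\bigcup_ju^{-j}C(\cL')\subset\cC'$ is a quasi-isomorphism modulo $p$. We also have $C_!(\cL)=\varprojlim C_!(\cL)/u^jC(\cL)$, and $u^{-j}C(\cL')$ is orthogonal to $u^{j+1}C(\cL)$. It is therefore enough to treat the graded pairings
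\[ \gr^{-j}C(\cL')\otimes\gr^jC(\cL)\quad(j\geq1),\qquad
C(\cL')/C_*(\cL')\otimes C_!(\cL)/uC(\cL). \]
They are perfect over $k_K$, with values in $\ol M_1/p$, by lemma \ref{grdual}. For the last one, we use that this lemma makes $H^0(\gr^0C(\cL))$ the $W$-dual of the torsion-free quotient of $H^1(\gr^0C(\cL'))$. They remain perfect after composition with $\tau$, by lemma \ref{trace}.

Now $\Sy_!(T)$ is an extension of $C_!(F)$ by $C_!(M)[-1]$. Likewise $\Et(T')/\Sy_*(T')$ is an extension of $\cC'/C_*(\MM')$ by $(\cC'/C_*(G'))[-1]$. By \eqref{cup}, the two subcomplexes are orthogonal, and two pairings remain. The first is \eqref{half} for $(G',F)$. The second is, up to sign, the composite of \eqref{half} for $(M',M)$ with
\[ \varphi:\cC'/C_*(\MM')\to\cC'/C_*(M'). \]
This map is a quasi-isomorphism by lemma \ref{residue}(2), applied for all $j\leq0$. The theorem follows.
\end{proof}

\section{Main results}\label{ch5}

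\subsection{Semistable representations}\label{mainss}

\begin{proof}[Proof of theorem A]
Everything except (2) is contained in theorem \ref{formula}. The triangle comes from theorem \ref{duality} and proposition \ref{etale}. The torsion subgroup of the $H^1$ of its third term is $H^2(\Sy_!(T))^\vee$. The connecting map restricts to
\[ \beta:H^2(\Sy_!(T))^\vee\to H^2(\Sy_*(T')). \]
The kernel of $\beta$ is the torsion subgroup of $H^1(K,T')/H^1(\Sy_*(T'))$, which is $\Phi_*(T')$. By local Tate duality, the dual triangle is
\[ \Sy_!(T)\to\RG(K,T)\to\RHom(\Sy_*(T'),\Zp)[-2]. \]
The same argument shows that $\beta^\vee$ has kernel $\Phi_!(T)$.
\end{proof}

\begin{proof}[Proof of corollary B]
If $V$ is crystalline, theorem A(2) and proposition \ref{h2}(4) give
\[ 1\leq c(T)\leq\gamma(V')^{-1}\cdot\#H^2(\Sy_!(T))\cdot\#H^2(\Sy_!(T')). \]
Under the hypotheses of (2) we have $\gamma(V')=1$ and $\gamma(V)=|d_K|_p^{\kappa(V)}$, and both groups vanish by proposition \ref{h2}(3). This proves (2).

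For (1), put $n=[K:\Qp]$ and apply proposition \ref{h2}(2). For each of $V$ and $V'$, we have $fd\,v_p((j_0-1)!)\leq2ndw$ and $v_p(\gamma^{-1})\leq\kappa\,(n+v_p(d_K))$. Since $\kappa(V)+\kappa(V')\leq dw$, we obtain
\[ v_p(c(T))\leq4ndw+ndw+2dw\,(n+v_p(d_K)). \]

For (3), let $\omega_1$ and $\omega_2$ be bases of $\det t_!(T)$ and $\det t_*(T')$. By theorem \ref{formula} and the exact sequence of theorem A, the left side of \eqref{cep} is
\[ \frac{\gamma(V)}{\gamma(V')}\cdot\frac{\nu_*(T')}{\nu(T)},\qquad\text{where}\quad
\frac{\gamma(V)}{\gamma(V')}=|\Gamma^*(V)|_p\,|d_K|_p^{\sum h_i-r}. \]
By lemma \ref{grdual}, $\nabla D'$ is the annihilator of $D^{N=0}$. Taking dual lattices gives $\nu_*(T')=[N\ol\MM:N\ol F{}^0]$. Since $\ol M=\varphi(\ol\MM)$, it follows that $\nu(T)/\nu_*(T')=\eta$, where $\eta=|\det_{\Qp}(\varphi\mid D/D^{N=0})|_p$.

We turn to the right side. The Weil group representation of $V$ is unramified and $|\det_{\Qp}(\varphi\mid D)|_p=q^{\sum h_i}$. The formulas of \cite[\S2.3]{BB} thus give
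\[ |\varepsilon(K,V)|_p=\eta\,|d_K|_p^{\,d-\sum h_i}. \]
The $\OO_K$-dual of $t_*(T')=G'^{\,0}/EG'^{\,-1}$ is $F^0/EF^{-1}$, which is the kernel of $M/EM\to t_!(T)$. The $\Zp$-dual is obtained by multiplying by the inverse different. So $\omega_2^{-1}\otimes\omega_1$ is $d_K^{\,r-d}$ times a basis $\omega_M$ of $\det_{\Zp}M/EM$.

Finally, $\det T$ is an unramified twist of $\Zp(\sum h_i)$, and $\mu/t$ maps to $1$ in $\mathbf C_p$. The period of $\det_{\OO_K}M/EM$ is therefore a unit times a power of $t$. Induction to $\Qp$ contributes the discriminant, so $|\alpha_{V,K}(\omega_M,T)|_p=|d_K|_p^{-d/2}$. Hence
\[ |\alpha_{V,K}(\omega_2^{-1}\otimes\omega_1,T)|_p=|d_K|_p^{\,d/2-r}, \]
and both sides of \eqref{cep} are equal to $\eta^{-1}|\Gamma^*(V)|_p\,|d_K|_p^{\sum h_i-r}$.
\end{proof}

\begin{rema}\label{recover}
Let $p$ be odd, $K$ unramified and $V$ crystalline. By \cite[th\'eor\`eme 4.1.2]{BB}, the defect of $C_{\mathrm{Iw}}(K_\infty/K,V)$ is a family of $p-1$ constants $a_i\in\Qp^\times/\Zp^\times$, which Tate twists permute cyclically. The proof of \cite[th\'eor\`eme 4.2.1]{BB} shows that $a_0$ is trivial if and only if $C_{\mathrm{EP}}(K,V)$ holds. Corollary B(3), applied to the twists of $V$, thus gives $C_{\mathrm{Iw}}(K_\infty/K,V)$. The same theorem then gives $C_{\mathrm{EP}}(K_n/K,V)$ for all $n$.
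\end{rema}

\subsection{Tame descent}\label{tame}

Suppose that $K=K_\circ(\mu_m,\pi)$, where $\pi^m$ is a uniformizer of $K_\circ$ and $\Delta=\mathrm{Gal}(K/K_\circ)$ has order prime to $p$. Let $T$ be a lattice in a representation $V$ of $G_{K_\circ}$ which is semistable over $K$. Then $\Delta$ acts on $P^\bullet$, through its action on $W$ and by $g(u_i)=(g\pi/\pi)u_i$. This action fixes $E$ and the $x^{[k]}$. By transport of structure, $\Delta$ acts on $\MM^\bullet$ and on all the objects built from it, compatibly with its action on $H^i(K,T)$. We write $q_\circ$, $\gamma_\circ(V)$ and $D_\circ$ for $q$, $\gamma(V)$ and $\dcris(V)$ relative to $K_\circ$.

\begin{prop}
If $\omega$ is a basis of $\det_{\Zp}(\pi\OO_K\otimes t_T)^\Delta$, then
\[ \Tam^0_{K_\circ,\omega}(T)=\gamma_\circ(V)\,q_\circ^{-\kappa(V)}\,[\ol M\cap D_\circ:\ol F{}^0\cap D_\circ]\cdot\#\Phi_!(T)^\Delta\cdot\#H^2(\Sy_!(T))^\Delta . \]
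\end{prop}

\begin{proof}
Taking $\Delta$-invariants is exact, and turns $H^0(K,T)$, $H^1_f(K,T)$ and $C_f(V)$ into the corresponding objects over $K_\circ$. So we must compute $\vol_\omega(\Sy_!(T)^\Delta)$. The maps $\pr$ and $\Sigma$ and the identifications \eqref{graded} are equivariant, so $(\Sy_!^{(1)})^\Delta$ has the same volume as $(uQ)^\Delta[-1]$.

In the proof of proposition \ref{tangent}, the invariants of $\ddR(V)/\Fil^{-i}$ form a $K_\circ$-space of the same dimension. The element $\pi E'(\pi)$ lies in $K_\circ$, where it generates the product of the maximal ideal and the different. Hence this volume is $\gamma_\circ(V)q_\circ^{-\kappa(V)}$. As in theorem \ref{formula}, the quotient $(\Sy_!/\Sy_!^{(1)})^\Delta$ contributes the index.
\end{proof}

This applies to every de Rham representation of $G_{K_\circ}$ of dimension $d<p-1$. Indeed, $\mathrm{GL}_d(\Qp^{\mathrm{nr}})$ has no element of order $p$, so inertia acts on $\mathbf D_{\mathrm{pst}}(V)$ through a cyclic group of order $m$ prime to $p$. Frobenius permutes the at most $d$ characters that occur. The order of $q_\circ$ modulo $m$ thus divides $d!$, and is prime to $p$.

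\subsection{De Rham representations}

We now prove theorem C. Let $V$ be de Rham and put
\[ \theta_L(T)=v_p(\Tam^0_{L,\omega_L}(T))+\kappa(V)\,v_p(d_L). \]
All constants below are independent of $L$. Changing $\mathfrak t$ changes $\theta_L$ by $O([L:K])$. The same is true of a change of $T$, because $H^0(L,T)$ and $H^1_f(L,T)$ have $O([L:K])$ generators. We take for $\mathfrak t$ the span of a basis $(b_i)_{h_i\geq1}$ of $t_V(K)$ adapted to the filtration, so that $b_i\in\Fil^{-h_i}$. In this paragraph $\Sig$, $E$, $M$, $Q$, $j_0$, and so on, are the objects relative to $L$.

\begin{lemm}\label{lower}
If $V$ is de Rham, then $\theta_L(T)\geq-O([L:K])$.
\end{lemm}

\begin{proof}
For $a\geq0$, let $\OO_L^{(a)}$ be the kernel of $\dd/\dd u:\Sig/E^{a+1}\to\Sig/E^a$. It is a lattice in $L$ contained in $\ainf+t^{a+1}\bdR^+$. On $E\Sig/E^{a+1}$, the map $\dd/\dd u$ is injective and triangular. The snake lemma gives
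\[ [\OO_L:\OO_L^{(a)}]\leq|a!|_p^{-[L:\Qp]}\,|d_L|_p^{-a}. \]

Take $n\geq\max(0,h_1,\dots,h_d)$ so large that $\mathbf U^0=V\otimes t^{-n}\bcris^+$ contains $\dcris^L(V)$ for all $L$. Put $\mathbf U^1=\mathbf U^0\oplus(V\otimes t^{-n}\bdR^+/\bdR^+)$. The fundamental sequence $0\to V\to\mathbf U^0\to\mathbf U^1\to0$ is an exact sequence of Banach spaces \cite[5.3.7]{Fo}. Choose an open bounded $G_K$-stable lattice $U^0\subset\mathbf U^0$ with $U^0\cap V=T$. Its image $U^1$ is open, by the open mapping theorem.

The complex $(U^0)^{G_L}\to(U^1)^{G_L}$ is a lattice in the complex $C_f(V)$ relative to $L$. Its $H^0$ is $H^0(L,T)$ and its $H^1$ injects into $H^1_f(L,T)$. Its volume is therefore at most $\Tam^0_{L,\omega_L}(T)$. Since $U^0$ and the $\ainf b_i$ are bounded, there is a constant $c$ such that
\[ (U^1)^{G_L}\supset p^c\Bigl((U^0)^{G_L}\oplus\bigoplus_i\OO_L^{(h_i-1)}b_i\Bigr). \]
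The lemma follows from the bound on the index of $\OO_L^{(a)}$.
\end{proof}

\begin{lemm}\label{upper}
If $V$ is semistable, then $\theta_L(T)\leq O([L:K])$.
\end{lemm}

\begin{proof}
The submodule $M\otimes\ainf$ of $T\otimes W(\Cf)$ does not depend on $L$, because it is determined by the pair $(T,\ddR(V)\otimes\bdR^+)$ \cite[Theorem 4.28]{BMS}. The map $\Sig\to\ainf$ is faithfully flat \cite[Lemma 4.30]{BMS}. So the base changes to $\ainf$ of all the $\cL^i$, and of $t_T$, do not depend on $L$ either. In particular $\omega_T$ and $\omega_L$ differ by $p^{O([L:K])}$.

By theorem A, it is now enough to show that $H^2(\Sy_?(T))$ has order $p^{O([L:K])}$, for both values of $?$ and every semistable $T$. We bound the three factors of proposition \ref{h2}(1). Write $e_L$ and $f_L$ for the absolute ramification index and residue degree of $L$. The first factor has the required size because $j_0=O(e_L)$.

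The third factor is at most $[\ol\cB{}^{-1}:\ol M]\cdot\#(\ol M/N\ol M)_{\mathrm{tors}}$. The lattices $\ol\cL{}^i\otimes W(\ol{\mathbf F}_p)$ do not depend on $L$, and the monodromy operator over $L$ is $e(L/K)$ times that over $K$. The valuation of this factor is thus $O(f_L(1+v_p(e_L)))$.

For the second factor, put $j=j_0$ and $\Lambda^a=\bigoplus_i(\Sig/E^{h_i+a})\,b_i$ for $a=0,-1$. By proposition \ref{hodge}, $\Lambda^a$ and $\cB^a/\cA^a$ are lattices in the same space. Their base changes to $\ainf$ do not depend on $L$. So each contains $p^c$ times the other, for a constant $c$.

The map $\ell$ of \eqref{ell} is injective on $Z^1(Q)$, since $H^1(Q)[1/p]=0$ and $\ell\circ\dd=u\,\dd/\dd u$. By \S\ref{log}, $\varphi^i(E)^{-1}\in p^{-h}\Sig/E^h$ for $i\geq1$. Hence $\ell$ sends $Z^1(u^jQ)$ into $p^{-c-h}u^j\Lambda^{-1}$, and
\[ \#H^1(u^jQ)\leq p^{O([L:K])}\Bigl[u^j\Lambda^{-1}:u\frac{\dd}{\dd u}(u^j\Lambda^0)\Bigr]. \]
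The $u^mb_i$ with $j\leq m<j+e_L(h_i-1)$ form a $W$-basis of $u^j\Lambda^{-1}$, and the image of $u\,\dd/\dd u$ contains $mu^mb_i$. The valuation of the last index is therefore at most $f_L\,d\,v_p((j+e_Lh)!)=O([L:K])$.
\end{proof}

\begin{proof}[Proof of theorem C]
Let $\widetilde K/K$ be a finite Galois extension, with group $\mathcal G$, over which $V$ is semistable. Write $V\otimes\Qp[\mathcal G]=V\oplus V_1$, and let $T_1$ be a lattice in $V_1$. As a $G_L$-module, $\Zp[\mathcal G]$ is a sum of $m=\#\mathcal G/[L\widetilde K:L]$ copies of the module induced from $L\widetilde K$.

Tamagawa numbers are invariant under induction and multiplicative in direct sums. The index of $\OO_L\otimes_{\OO_K}\OO_{\widetilde K}$ in the maximal order is $p^{O([L:K])}$, and $m\,v_p(d_{L\widetilde K})=\#\mathcal G\cdot v_p(d_L)+O([L:K])$. Therefore
\[ \theta_L(T)+\theta_L(T_1)=m\,\theta_{L\widetilde K}(T)+O([L:K]). \]
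The right side is at most $O([L:K])$, by lemma \ref{upper} over $\widetilde K$. Each term on the left is at least $-O([L:K])$, by lemma \ref{lower}. Hence $\theta_L(T)=O([L:K])$.
\end{proof}

\end{document}
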